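# The linear Landau equation from Newtonian dynamics with almost polynomially many collisions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Catapano derived the linear Landau equation for a tagged particle in an equilibrium gas of $N$ interacting particles, with coupling $\alpha^{-1/2}$ and collision rate $\alpha\simeq(\log\log N)^{1/2}$. For potentials with an analytic radial profile, we prove the same strong convergence whenever $1\ll\alpha\le N^{c/\log\log N}$. The dynamics is deterministic and all particles interact. In place of an expansion in collision trees, the proof uses convexity of the action and an entropy count.

## 1. Results

Let $M$ be the standard Gaussian density on $\mathbb R^3$; other temperatures follow by scaling. Consider $N$ particles $z_i=(x_i,v_i)\in\mathbb T^3\times\mathbb R^3$ with Hamiltonian
$$\mathcal H_N=\tfrac12\sum_i|v_i|^2+U_N,\qquad U_N=\lambda\sum_{i<j}\Phi\Big(\frac{x_i-x_j}\epsilon\Big),\qquad N\epsilon^2=\alpha .$$

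**Hypothesis.** The potential $\Phi(x)=\varphi(|x|)$ is $C^2$ and not identically zero. The profile $\varphi$ is nonincreasing and vanishes on $[1,\infty)$. Its restriction to $[0,1]$ extends analytically to a neighbourhood of $[0,1]$.

Examples are $(1-|x|^2)_+^n$ for integers $n\ge3$. Apart from analyticity, these are the assumptions of [5]. Our class is $C^2$-dense in the class of [5]: shrink the support slightly and replace $\varphi'$ by a Bernstein polynomial.

Let $\mathbb E$ denote expectation under the Gibbs measure $\mu_N\propto e^{-\mathcal H_N}$, and put
$$g_N(t,z)=\mathbb E\big[g_0(z_1(0))\mid z_1(t)=z\big].$$
Thus $Mg_N(t)$ is the first marginal of the solution of Liouville's equation with datum $g_0(z_1)\mu_N$.

With $w=v-v_*$, the linear Boltzmann and Landau operators are
$$\mathcal L_\alpha g=\alpha\int M(v_*)|w|\int_{b\perp w,\ |b|<1}[g(v')-g(v)]\,db\,dv_*,$$
$$\mathcal Lg=A\int\frac{M(v_*)}{|w|^3}\big[|w|^2\Delta_v g-w\cdot D_v^2g\,w-4w\cdot\nabla_v g\big]dv_* .$$
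Here $v'$ is the velocity after scattering by $\lambda\Phi$ with impact vector $b$, and
$$A=\frac14\int_{\mathbb R^2}|\nabla W|^2=\frac1{8\pi}\int_0^\infty r^3\hat\Phi(r)^2dr,\qquad W(b)=\int_{\mathbb R}\Phi(b,s)\,ds .$$
Let $g^\alpha$ and $g$ solve $(\partial_t+v\cdot\nabla_x)g^\alpha=\mathcal L_\alpha g^\alpha$ and $(\partial_t+v\cdot\nabla_x)g=\mathcal Lg$, both with datum $g_0$.

**Theorem A.** There is $c=c(\Phi)>0$ such that the following holds. If $\lambda=\alpha^{-1/2}$, $\alpha\to\infty$ and $\alpha\le N^{c/\log\log N}$, then for every $T$ and every $g_0\in L^2(M\,dx\,dv)$,
$$\sup_{t\le T}\|g_N(t)-g(t)\|_{L^2(M\,dx\,dv)}\longrightarrow0 .$$

**Theorem B.** With the same $c$, let $1\le\alpha\le N^{c/\log\log N}$ and $\alpha^{-1/2}\le\lambda\le1$. For large $N$,
$$\sup_{t\le T}\|g_N(t)-g^\alpha(t)\|_{L^1(M\,dx\,dv)}\le C(\Phi,T)\,\|g_0\|_{W^{1,\infty}}\,N^{-c/\log\log N}.$$

### Previous results

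- Catapano [5] proved $\|Mg_N(t)-Mg(t)\|_{L^2(M)}\to0$ for $\alpha\simeq(\log\log N)^{1/2}$, building on the hard-sphere work of Bodineau, Gallagher and Saint-Raymond [2].
- Fougères [12] improved the hard-sphere convergence rate, for up to $(\log\log N)^{1/2-}$ mean free times.
- Le Bihan [13] derived the linearized Landau equation for equilibrium fluctuations, with collision rate $o((\log\log N)^{1/6})$.
- The nonlinear Boltzmann equation has been derived for long times, for hard spheres [8] and for short-range potentials [9, 15].
- Bodineau and Le Bris [4] derived the linear Landau equation at high density in dimension $d\ge4$, for background particles that do not interact with each other.

To my knowledge, no previous derivation for a fully interacting gas allows more than a power of $\log\log N$ collisions per particle. Theorems A and B allow $\exp((\log N)^\theta)$ collisions for every $\theta<1$. They need analyticity, which [5] does not assume. They do not reach the full weak-coupling scaling $\alpha=\epsilon^{-1}$.

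### Method

When $\alpha\gg\log N$, one expects the past of a particle to involve the whole gas, so we do not trace it back. Instead we select some collisions, discard the colliding particles afterwards, and turn their outgoing directions by an angle $a$. Apart from a few defects the action is convex. As a result, the rest of the trajectory needs to move by only about $\epsilon a$ per particle.

An entropy count then shows that the selected directions are nearly uniform at scale $a$, conditionally on the rest. Since $a\gg\epsilon$, this randomizes the next collision partner.

The convexity is the mechanism of dispersing billiards [16], used as in the anti-integrable limit [1]. The principle that maximal entropy forces smooth conditional measures on unstable leaves comes from smooth ergodic theory [14]. Lemma 3 is a dynamical cluster bound in the spirit of [3].

## 2. Conventions

We work under the assumptions of Theorem B, with $N$ large, $|g_0|\le1$ and $\operatorname{Lip}g_0\le1$. We write $X\lesssim Y$ for $X\le N^{o(1)}Y$, uniformly in the parameters. This absorbs powers of $\alpha$, $1/\lambda$ and $V:=\log N$. The Gaussian mass of speeds above $V-1$ is smaller than every power of $N$, and we discard it when estimating integrals over boundedly many particles.

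With $\gamma\in(0,\frac12]$ from Lemma 1 and a small $\sigma>0$, set
$$1/p=\lceil\epsilon^{-\sigma}\rceil,\qquad \tau=p^4,\qquad H=p^{16},\qquad h=p^{24},\qquad \kappa=h^{1/\gamma}\le h^2 .$$
Time is cut into nested *periods* of length $\tau$, *blocks* of length $H$ and *windows* of length $h$.

The letter $P$ denotes a bound $\kappa^{-C}$, with $C$ independent of $\sigma$, and may change from line to line. Only finitely many such bounds occur. We fix $\sigma$ so small that all of them are at most $\epsilon^{-1/100}$. Finally, set
$$\ell=\frac{2c\log N}{\log\log N},\qquad L=\tau\Big\lfloor\frac{\ell}{\alpha\tau}\Big\rfloor,$$
so that $\alpha\le e^{\ell/2}$. The constant $c$ is fixed in Lemma 4.

A *cluster* of a time interval is a component of the graph joining particles that come within distance $\epsilon$ during that interval. A cluster evolves as an isolated system. The *free flight* of a particle in a window is the straight motion issued from its state at the start of the window. We identify a state at a given time with the *line* it generates.

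We use two facts about the Lebesgue measure of lines. All lines and curves here have speed at most $10V$, and all times lie in $[0,T]$.

- **(G1)** The lines that come within $3\epsilon$ of a given curve during an interval of length $u\ge\epsilon$ have measure $\lesssim\epsilon^2u$.
- **(G2)** The lines that come within $3\epsilon$ of two given curves, at times at least $u\ge4\epsilon$ apart, have measure $\lesssim\epsilon^4u^{-3}$.

To see this, discretize time with step $\epsilon$. At fixed times the conditions have measure $\lesssim\epsilon^3$ and $\lesssim\epsilon^6u^{-3}$ respectively.

## 3. Two-body collisions

For two incoming lines, let $q$ and $w$ be the relative position and velocity. Let $u$ be the time of closest approach, and put $b=q(u)/\epsilon$, $\beta=|b|$ and $\omega=|w|$. Then $dq=\epsilon^2\omega\,du\,db$.

For $0<\beta<1$, let $R(r)=1-\beta^2/r^2-4\lambda\varphi(r)/\omega^2$. We have $R'\ge2\beta^2$ on $(0,1]$, so $R$ has one zero $r_*\in[\beta,1)$. The deflection angle and the delay are
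$$\vartheta=2\arccos\beta-2\int_{r_*}^1\frac{\beta\,dr}{r^2\sqrt R},\qquad d=2\int_{r_*}^1\frac{dr}{\sqrt R}-2\sqrt{1-\beta^2}.$$
Write $R=(r-r_*)\tilde R$ with $\tilde R\ge2\beta^2$, and rescale $[r_*,1]$ to $[0,1]$. This shows that $\vartheta$ and $d$ are analytic in $(\beta,\omega)$. It also bounds their derivatives of any fixed order by $P$ when $\beta,1-\beta,\omega\ge\kappa/4$.

Call $(b,w)$ *regular* if $\beta$, $1-\beta$, $\omega$, $\sin\vartheta$ and $|\partial_\beta\vartheta|$ are all at least $\kappa$.

**Lemma 1.** There is $\gamma=\gamma(\Phi)\in(0,\frac12]$ such that the non-regular $(b,w)$ with $|b|<1$ and $|w|\le10V$ have measure $\lesssim\kappa^\gamma$.

*Proof.* Here "subanalytic" means globally subanalytic; see [10] for the standard facts used. A function is *constructible* if it is a polynomial in subanalytic functions and in logarithms of positive ones. A convergent integral of a subanalytic function over some of its variables is constructible in the others [6, 7].

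Hence $\vartheta$ is constructible in $(\beta,\varsigma)\in(0,1)^2$, where $\varsigma=\omega^2/(\omega^2+\lambda)$. It is analytic, lies in $(0,\pi)$, and tends to $0$ as $\beta\to1$. So $\vartheta$, $\pi-\vartheta$ and $\partial_\beta\vartheta$ are nonzero almost everywhere. Since $\omega^2d\omega\lesssim d\varsigma$, it suffices to prove the following: an almost everywhere nonzero constructible function $f$ on a bounded domain satisfies $|\{|f|\le\kappa\}|\le C\kappa^\gamma$ for some $\gamma>0$.

This property is stable under products. Up to a null set, we may cut the domain into finitely many connected open subanalytic pieces on which the subanalytic functions involved are analytic, and either identically zero or nowhere zero. For subanalytic $f$, the property follows from Łojasiewicz's inequality $|f|\ge C^{-1}\operatorname{dist}(\cdot,\text{boundary})^C$.

In general, write $f=\sum_Ia_I\prod_j(\log h_j)^{I_j}$. We induct on the largest $I$ with $a_I\neq0$, in graded lexicographic order. If $f/a_I$ is constant, we are done. Otherwise some partial derivative $f_1$ of $f/a_I$ is analytic and not identically zero. It has a smaller leading index, so it has the property.

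By o-minimality of $\mathbb R_{\rm an,exp}$, the set $\{|f/a_I|\le\kappa,\ |f_1|\ge\sqrt\kappa\}$ meets each line in the direction of differentiation in boundedly many intervals. Each has length at most $2\sqrt\kappa$. So $f/a_I$, and hence $f$, has the property. ∎

An isolated pair makes a *regular collision* in a window if its incoming speeds are at most $V$, $(b,w)$ is regular, and $u$ lies in the window at distance at least $\kappa$ from its ends. The interaction then lasts at most $P\epsilon$. Since $V\tau\ll1$, the pair cannot meet again within time $\tau$ unless a third particle intervenes. By Lemma 1,
$$M^{\otimes2}\{\text{the pair interacts in a given window, but not by a regular collision}\}\lesssim\epsilon^2h^2. \tag{1}$$

**Lemma 2.** Consider a regular collision, allowing $\kappa/2$ and $2V$ in place of $\kappa$ and $V$. Let $\mathbf x^\pm,\mathbf v^\pm\in\mathbb R^6$ be the locally lifted positions and the velocities at the two ends of the window. Let $X^\pm$ and $q^\pm$ be the centre of mass and the relative position. The collision belongs to a smooth family of collisions, parametrized by $(\mathbf x^-,\mathbf x^+)$ in a ball of radius $1/P$, with the following properties.

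1. $\mathbf v^\pm=\pm\nabla_{\mathbf x^\pm}\mathcal A+\epsilon\rho^\pm$ with $\|\rho^\pm\|_{C^2}\le P$, where
$$\mathcal A=\frac{|X^+-X^-|^2}h+\frac{(|q^-|+|q^+|)^2}{4h}.$$
2. The *twist* $|\det(\partial\mathbf v^-/\partial\mathbf x^+)|$ is positive, and its logarithm is $P$-Lipschitz.
3. At each point there is an orthogonal matrix $O$ such that the Hessian satisfies $D^2\mathcal A(\eta^-,\eta^+)\ge|\eta^+-O\eta^-|^2/2h$.

Moreover, the flow over the window is $\epsilon^{-2}$-Lipschitz within distance $\epsilon^3$ of the initial state.

*Proof.* The relative motion is planar. If $\Theta$ is the angle between $-q^-$ and $q^+$, the boundary conditions read
$$\Theta=\vartheta(\beta,\omega)+\sum_\pm\arcsin\frac{\epsilon\beta}{|q^\pm|},\qquad \omega h=\sum_\pm\sqrt{|q^\pm|^2-\epsilon^2\beta^2}+\epsilon\,d(\beta,\omega).$$
We have $|q^\pm|,\sin\Theta\ge1/P$. The Jacobian of this system in $(\beta,\omega)$ is $h\,\partial_\beta\vartheta+O(P\epsilon)$. The implicit function theorem gives $(\beta,\omega)$ on a ball of radius $1/P$, with derivatives bounded by $P$. The vector $w^\pm$ makes the angle $\iota^\pm=\arcsin(\epsilon\beta/|q^\pm|)$ with $\pm q^\pm$. This proves 1.

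In spherical coordinates about $-q^-$,
$$\Big|\det\frac{\partial w^-}{\partial q^+}\Big|=\frac{\omega^2\sin\iota^-}{|q^+|^2\sin\Theta}\,\Big|\det\frac{\partial(\omega,\iota^-)}{\partial(|q^+|,\Theta)}\Big| .$$
This is $\epsilon^2$ times a function with values in $[1/P,P]$ and gradient at most $P$. The centre of mass contributes a constant factor. This proves 2.

Split $\delta q^\pm$ into parts parallel and orthogonal to $q^\pm$. The Hessian of the second term of $\mathcal A$ is at least
$$\frac1{2h}\big[(\delta q^-_\parallel+\delta q^+_\parallel)^2+|\delta q_\perp^-|^2+|\delta q_\perp^+|^2\big]\ge\frac1{4h}|\delta q^+-O'\delta q^-|^2,$$
for any orthogonal $O'$ sending $q^-/|q^-|$ to $-q^+/|q^+|$. Since $|\eta|^2=2|\delta X|^2+\frac12|\delta q|^2$, this proves 3.

Finally, $b$ is a $P/\epsilon$-Lipschitz function of the initial state, which gives the last assertion. ∎

For a single free particle, 1–3 hold with $\mathcal A=|x^+-x^-|^2/2h$ and $\rho^\pm=0$.

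## 4. Equilibrium estimates

Let $\mu_n$, $n\le N$, be the $n$-particle Gibbs measure with the same $\epsilon$ and $\lambda$. Adding a particle multiplies the configurational partition function by at least $1-C\alpha\epsilon$. Since $\Phi\ge0$,
$$\mu_n\le e^{C\alpha\epsilon k}\,(e^{-U_k}M^{\otimes k})\otimes\mu_{n-k},\qquad\|\mu_n-M\otimes\mu_{n-1}\|_{TV}\le C\alpha\epsilon. \tag{2}$$

**Lemma 3.** Take $k$ particles, some of them marked, and let $u\ge\epsilon$. Run two systems on $[0,u]$: all $k$ particles, and the unmarked ones alone. Join two labels if they come within $\epsilon$ in either system. For $1\le j\le k$, let $\Omega$ be the set of initial states for which this graph has at most $j$ components. Then
$$\frac{N^k}{k!}\int_\Omega e^{-U_k}M^{\otimes k}\le C_0^k\,N^j(\alpha u)^{k-j},$$
with an absolute constant $C_0$.

*Proof.* To treat initial overlaps, extend time to $s\in[-u,0]$ with frozen particles and contact distance $\epsilon(1+s/u)$. Fix the initial velocities and a number $\mathcal E\ge k$.

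For a partition of the labels, consider the positions for which each part, evolved alone, is connected by time $s$, and the energies of the parts sum to at most $\mathcal E$. Let $Z_r(s)$ be the measure of this set, summed over all partitions into $k-r$ parts. Then $Z_0\le1$.

Take a configuration counted in $Z_{r+1}(s)$, and let $s_1$ be the first time at which all parts are connected. Some part splits into two pieces that are each connected by time $s_1$ and first touch each other at $s_1$. Until then the pieces evolve alone, so the refined partition is counted in $Z_r(s_1)$.

The latter condition is invariant under translating one piece. The translations that bring $i$ and $i'$ into contact during $ds_1$ have measure at most $4\pi\epsilon^2(|v_i-v_{i'}|+1)ds_1$. In both systems $\sum_i|v_i|\le\sqrt{2k\mathcal E}$. Therefore
$$Z_{r+1}(s)\le C\epsilon^2k^{3/2}\mathcal E^{1/2}\int_{-u}^sZ_r,\qquad\text{so}\qquad Z_r(u)\le\frac{(C\epsilon^2uk^{3/2}\mathcal E^{1/2})^r}{r!}.$$

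A state of $\Omega$ with energy at most $\mathcal E$ is counted in $Z_r(u)$ for $r=k-j$: perform its first $r$ mergers in chronological order. Now use
$$e^{-\mathcal H_k}\le e^{-\sum|v_i|^2/4}\cdot\tfrac12\int_0^\infty e^{-\mathcal E/2}\mathbf 1_{\mathcal H_k\le\mathcal E}\,d\mathcal E .$$
This bounds the integral over $\Omega$ by $C^k(\epsilon^2uk^2)^r/r!$. Conclude with $k^r/r!\le e^k$ and $k^r/k!\le e^k$. ∎

**Lemma 4 (deletion).** If $c$ is small enough and $n\le N$, the following holds with $\mu_n$-probability at least $1-N^{-10}$. For every set $D$ of labels, deleting $D$ at time $0$ alters at most $p^{-1/2}|D|$ trajectories on $[-L,L]$.

*Proof.* Let $u=c_0/\alpha$ with $c_0=1/(8C_0)$. On $[0,u]$, the labels altered by deleting $D$ lie in those components of the two-system graph that meet $D$. The union of these components evolves alone in both systems. By (2) and Lemma 3, summing over markings, the probability that some set of at most $j$ labels alters more than $C_1j\log N$ labels is at most
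$$\sum_{k>C_1j\log N}(4C_0)^kN^jc_0^{k-j}\le N^{-20j}, \tag{3}$$
for a suitable constant $C_1$.

Now fix $D$ with $|D|=j$. At every time, the full system has law $\mu_n$ and the reduced system has law at most $2^j\mu_{n-j}$. Suppose that by time $lu$ at most $j_l\ge j$ labels have been altered, counting $D$. Compare both systems with the one obtained by deleting all these labels at time $lu$. By (3), we may take $j_{l+1}=\lceil2C_1\log N\rceil j_l$, except with probability $2^{j+1}N^{-20j}$.

Sum the exceptional probabilities over $D$, over the at most $\ell/c_0+1$ steps, and over both time directions. The total growth factor is at most $N^{3c/c_0}$, which is at most $p^{-1/2}$ for small $c$. ∎

Define the *weight* of a symmetric property $\mathcal W$ of finite configurations by
$$\mathsf w=\sum_{k\ge1}\frac{(6N)^k}{k!}\int_{\mathcal W}e^{-U_k}M^{\otimes k}.$$
Let $X$ be the largest number of labels covered by disjoint subconfigurations with this property. Bound $e^X$ by a sum over all disjoint families and use (2). This gives $\mathbb E_{\mu_n}e^X\le e^{\mathsf w}$. Hence $\mathbb E_{\mu_n}X\le\mathsf w$, and under any law bounded by $e^{C\alpha\epsilon N}\mu_n$,
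$$\mathbb P(X\ge\mathsf w+N\sqrt\epsilon)\le e^{-N\sqrt\epsilon/2}. \tag{4}$$
By Lemma 3, for fixed $k$ and $h\le u\le\tau$,
$$\text{clusters of at least }k\text{ particles over a time }u\text{ have weight}\lesssim Nu^{k-1}. \tag{5}$$

## 5. Test lines in an equilibrium gas

Fix $t\in\tau\mathbb N$ with $t\le T$. For $s\in\tau\mathbb N$ with $s\le t$, put $s'=\min(s+L,t)$. Let $\mathbb D=\mathbb T^3\times B(0,3V)$.

Let $Y$ be a particle system on $[s,s']$. Its *segments* are the free flights of its particles in the windows. Let $z=(x,v)$ be a line, given by its state at time $s$.

- The line *hits* a segment of velocity $v_*$ if $|v_*|\le V$, the time $u$ of closest approach lies in the window, and $|b|<1$.
- It *nearly hits* the segment if $|v_*|\le2V$ and they come within $2\epsilon$ during the window.

Let $\xi(z,Y)=(u,b,v_*)$ be the first hit, and put $\xi=\dagger$ if there is none. Let $\pi_z$ be the law of the first point, or $\dagger$, of a Poisson process on $[s,s')$ with intensity $\alpha|v-v_*|M(v_*)\,du\,db\,dv_*$.

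**Lemma 5.** Let $Y$ have law $\mu_n$ with $n\in\{N-1,N-2\}$. Let $\Delta$ be a shift with velocity part at most $1$, such that the lines $z$ and $z+\Delta$ stay at least $\epsilon^{3/5}$ apart on $[s,s']$. Then
$$\int_{\mathbb D}\big\|\operatorname{Law}\big(\xi(z,Y),\xi(z+\Delta,Y)\big)-\pi_z\otimes\pi_{z+\Delta}\big\|_{TV}\,dz\lesssim h .$$

*Proof.* All errors below are integrated over $z$. Let $\eta_k$ be the set of hits of the two lines in window $k$, each marked by its line. Let $\eta_{<k}$ be the earlier hits, and let $\varpi_k$ be the Poisson intensity for the two lines in window $k$.

First, $\mathbb E|\eta_k|(|\eta_k|-1)\lesssim h^2$. For two different particles this follows from (2) and (G1). One particle can hit both lines only at times at least $\epsilon^{3/5}/10V$ apart. By (G2), this contributes $\lesssim N\epsilon^{4-9/5}\le h^2$.

Next we claim that, uniformly over $|f|\le1$, which may depend on $z$,
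$$\Big|\mathbb E\sum_{\xi\in\eta_k}f(\eta_{<k},\xi)-\mathbb E\int f(\eta_{<k},\xi)\,\varpi_k(d\xi)\Big|\lesssim h^2. \tag{6}$$
The first term is $n$ times the contribution of one fixed particle. Delete that particle at the start of window $k$ and run the others backwards. Let $\eta'_{<k}$ be the resulting hits. By Lemma 4, at most $P$ segments are altered.

Hits in the first $\kappa$ units of time of the window contribute $\lesssim\kappa$. For any other hit, $\eta'_{<k}\ne\eta_{<k}$ forces one of the lines to hit an altered segment at least $\kappa$ earlier. By (G2), applied to $z$ with $Y$ fixed, this contributes at most $PN\epsilon^4$. So we may replace $\eta_{<k}$ by $\eta'_{<k}$.

By (2) and (G1), replacing $\mu_n$ by $M\otimes\mu_{n-1}$ at the start of the window costs $\lesssim h\epsilon$. The fixed particle is now independent of $\eta'_{<k}$. Its hits, multiplied by $n$, have intensity $\varpi_k$, up to the factor $n/N$ and the speed cutoff. Finally, by (2), (G1) and Lemma 4, the law of $\eta'_{<k}$ is within $\lesssim\epsilon$ of the original law of $\eta_{<k}$. This proves (6).

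The two estimates show that the law of $(\eta_{<k},\eta_k)$ is within $\lesssim h^2$ of $\operatorname{Law}(\eta_{<k})\otimes\operatorname{Poisson}(\varpi_k)$. Sum over the at most $T/h$ windows. ∎

## 6. Outgoing directions are conditionally uniform

Let $a\in\{\epsilon^{1/2},\epsilon^{1/8}\}$ and $\delta=a\epsilon^{0.95}$. Cut the faces of $[-1,1]^3$ into equal squares of side comparable to $a$, and project them radially onto $S^2$. We call the images *cells*.

Fix $s\in\tau\mathbb N$ with $0<s\le t$. A *clean pair* is a two-particle cluster of the period $[s-\tau,s]$ that makes a regular collision in one of its windows. Its *direction* $\theta$ is $q/|q|$ at the end of that window.

Let $S=\{1,\dots,\lceil pN\rceil\}$. A *source* is a clean pair contained in $S$. By (2), the expected number of sources is $\lesssim Np^2\tau$.

Let $Y$ be the system on $[s,s']$ obtained by deleting $S$ at time $s$. The *truncated orbit* is the true dynamics on $[0,s]$ followed by $Y$. By (2), estimate (4) applies to it at every time.

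### 6.1 Defects

A *slot* is a label together with a window. We declare the following slots of the truncated orbit to be *reset*.

- **(a)** The slots of any window cluster that is neither a singleton of speed at most $V$ nor a regular collision.
- **(b)** All slots, throughout a block, of any block cluster that has at least four particles, or has three particles and at least three regular collisions.
- **(c)** In each window, the members of a maximal disjoint family of near misses, chosen by a fixed rule, and their collision partners.

Here a *near miss* is either a pair whose free flights have minimal distance in $(\epsilon,(1+\kappa)\epsilon]$, or a triple in which one free flight comes within $2\epsilon$ of the other two.

Every remaining slot is free or belongs to a regular collision. By maximality in (c),
$$\text{two non-reset free flights that are not partners stay more than }(1+\kappa)\epsilon\text{ apart.} \tag{7}$$

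By (1), (5) and (G1), the properties in (a) and (c) have weight $\lesssim Nh^2$ per window. The first property in (b) has weight $\lesssim NH^3$.

For the second property in (b), take the window of a regular collision that is neither the first nor the last. The third particle is free during this window. The last contact before the window and the first contact after it must both involve that particle. So its line meets an incoming line and an outgoing line of the pair, at times at least $h$ apart. By (G2) and invariance of the three-body Gibbs weight, the weight is at most $PN^3\epsilon^6\le P$.

Since $H^3/h=h$, there is an event $\mathcal G$ of probability at least $1-N^{-2}$ on which:

1. the number $m$ of reset slots is $\lesssim Nh$;
2. the number of labels in clusters of $[s-\tau,s]$ of size at least three is $\lesssim N\tau^2$;
3. the energy is at most $N^{3/2}$;
4. no source direction is within $\epsilon^9$ of a cell boundary;
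5. every straight motion over a window of $[s,s']$ is nearly hit by at most $\log N$ of the lines $z_i(s)\in\mathbb D$.

Items 1 and 2 follow from (4). Items 3 and 4 follow from (2), using rotation invariance of the two-body problem for item 4. For item 5, the probability that $k$ of the lines come within $3\epsilon$ of a fixed segment is at most $(N^{o(1)}h)^k$, by (2) and (G1). Then take a union bound over a net of polynomial size.

### 6.2 Schemes

A source is *active* if it has no reset slot in $[s-\tau,s]$. We call its collision *terminal*, and drop both of its labels after that window. The other labels of $S$ are dropped at time $s$.

The *scheme* $\Gamma$ records an instruction for each remaining slot: free, reset, or collide with a specified label. It also records which collisions are terminal.

A scheme with $m$ resets defines an orbit for arbitrary *data* $\zeta$. The data consist of $N$ initial states and $m$ further states, ordered by window and then by label. Free slots follow the free flow, and collision slots follow the two-body flow. The state at the end of a reset slot is read from the data.

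Let $\Lambda_m$ be the probability measure on data under which the initial states have law $M^{\otimes N}$ and the other states are independent and uniform on $\mathbb T^3\times B(0,N)$. Let $\Lambda$ be the measure on pairs $(\Gamma,\zeta)$ that equals $\Lambda_m$ on each scheme with $m$ resets.

Now sample the gas conditionally on $\mathcal G$, and take its scheme and its data. To each reset state, add an independent uniform error in a ball of radius $r_0=\epsilon^{C/H}$. Let $\nu$ be the law of the resulting *sample* $(\Gamma,\zeta)$. The errors serve only to give $\nu$ a density; the sample still determines the true orbit.

An error grows by a factor at most $1+h$ in a free slot and at most $\epsilon^{-2}$ in a collision. By (b), a time-ordered chain of collisions of $\Gamma$ has at most two members in each block. So, for large $C$, the orbit of a sample stays within $\epsilon^{10}$ of the truncated orbit. By (2),
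$$\log\frac{d\nu}{d\Lambda}\le1+C\alpha\epsilon N+m\log(CN^3r_0^{-6})\lesssim\frac{Nh}H=N\tau^2. \tag{8}$$

### 6.3 Leaves

A *node* is a label at an endpoint of one of its slots. It is *initial* if it is at time $0$ or ends a reset slot. It is *final* if it does not begin a free or collision slot. There are equally many initial and final nodes. Define
$$\Psi(\zeta)=(\text{velocities at initial nodes},\ \text{positions at final nodes}).$$
For a terminal collision $e$, we write its two final positions as $(X_e,|q_e|,\theta_e)$.

**Lemma 6.** Let $(\Gamma,\zeta)$ be a sample, and let $\mathcal C$ be the product of the cells containing its directions $\theta_e$. There is a continuous family $(\zeta^{\theta'})_{\theta'\in\mathcal C}$ through $\zeta$ along which $\Psi$ changes only by the substitution of $\theta'$ for $\theta$. Moreover:

1. The vector of states at all nodes, except the ends of terminal collisions, moves by at most $P\sqrt N\epsilon a$ in Euclidean norm. In particular, at most $PN\epsilon^{0.1}\le Nh$ of these states move by more than $\delta$.
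2. $\Psi$ is a local diffeomorphism at each $\zeta^{\theta'}$, and $\log|\det D\Psi|$ oscillates by at most $PNa$ along the family.

*Proof.* Prescribe the value of $\Psi$. Take as unknown the vector $y$ of positions at non-final nodes, in a Euclidean ball of radius $1/P$ about its original value.

By Lemma 2, each free or collision slot assigns velocities to its end nodes. At a non-final node, take the velocity assigned by the preceding slot, or the prescribed velocity if the node is initial. Subtract the velocity assigned by the following slot, and call the vector of these differences $E$. Zeros of $E$ are orbits of $\Gamma$.

By Lemma 2, $D_yE$ is the Hessian of the sum of the actions $\mathcal A$, up to an error of operator norm at most $P\epsilon$. Let $\eta$ be a variation of $y$, extended by zero to final nodes. Let $\eta^k$ be its part at time $kh$, and let $Q_k$ be the Hessian of the actions in window $k$. Part 3 of Lemma 2 gives
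$$|\eta^{k-1}|\le|\eta^k|+\sqrt{2hQ_k(\eta)} .$$
All nodes at time $s'$ are final. Summing backwards from there, we obtain
$$\langle D_yE\,\eta,\eta\rangle\ge|\eta|^2/P. \tag{9}$$

The actions $\mathcal A$ do not depend on the directions $\theta_e$. So at the original $y$, replacing $\theta$ by $\theta'$ produces only
$$|E|\le P\sqrt N\epsilon a\le P\epsilon^{1/8}.$$
By (9) and Brouwer's theorem, $E$ has a unique zero in the ball. It lies within $P\sqrt N\epsilon a$ of the centre and depends smoothly on $\theta'$. Velocities are $P$-Lipschitz functions of neighbouring positions. This proves 1.

Now regard $E$ as a function of all positions. Its derivative in the non-initial positions is block triangular in time, and the absolute value of its determinant is the product of the twists. Its derivative in the non-final positions is $D_yE$. Hence
$$|\det D\Psi|=|\det D_yE|\Big/\prod\text{twists}\ne0 .$$
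Along the family, the sum of the displacements of all positions is at most $PNa$. So the logarithm of the product of the twists changes by at most $PNa$, and $D_yE$ changes by at most $PNa$ in trace norm. Inequality (9) persists under convex combinations of matrices. Therefore $\log\det D_yE$ also changes by at most $PNa$. ∎

Call this family a *leaf*. It is a continuous section of a local diffeomorphism over a connected set, so two leaves that meet coincide. We may label a leaf by its point over the centres of the cells. Let $\mathcal B$ be the union of the leaves of all samples.

**Lemma 7.** $\log\Lambda(\mathcal B)\lesssim N\tau^2$.

*Proof.* It suffices to bound, for fixed data $\zeta'$, the number of schemes $\Gamma$ with $(\Gamma,\zeta')\in\mathcal B$. Given such a $\Gamma$, choose a sample on the same leaf.

Call a slot *exceptional* if it is reset, if its starting state differs from that of the sample by more than $\delta$, or if it is the partner of such a slot. Make two lists:

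- the exceptional slots, with their instructions;
- the labels of $S$ that, in the sample, have a reset slot in $[s-\tau,s]$ or belong to a cluster of that period of size at least three.

The lists have $\lesssim N\tau^2$ entries. So there are at most $\exp(N^{1+o(1)}\tau^2)$ possible pairs of lists.

The lists and $\zeta'$ determine $\Gamma$, window by window. Indeed, the earlier instructions determine the states at the start of a window. By (7) and $\delta\ll\kappa\epsilon$, two non-exceptional labels are partners exactly when their free flights come within $\epsilon$. A collision is terminal exactly when it occurs in $[s-\tau,s]$ between two labels of $S$ absent from the second list. ∎

**Proposition 8.** With the sum taken over terminal collisions,
$$\mathbb E_\nu\sum_e\big\|\operatorname{Law}(\theta_e\mid\text{leaf})-\operatorname{Unif}(\text{cell of }\theta_e)\big\|_{TV}\lesssim Np^3\tau .$$

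*Proof.* Let $\bar\Lambda$ be the normalized restriction of $\Lambda$ to $\mathcal B$. By (8) and Lemma 7, the relative entropy of $\nu$ with respect to $\bar\Lambda$ is $\lesssim N\tau^2$. By the chain rule, so is the mean relative entropy of their conditional laws on leaves.

The density of $\Lambda_m$ depends only on the velocities at initial nodes, so it is constant on each leaf. By the area formula, the conditional law of $\theta$ under $\bar\Lambda$ has density proportional to $|\det D\Psi|^{-1}$. By Lemma 6, replacing it by the uniform law on $\mathcal C$ adds at most $PNa\le N\tau^2$ to the entropy.

The uniform law is a product measure, so this entropy bounds the sum of the entropies of the individual $\theta_e$. Pinsker's inequality and Cauchy–Schwarz now give the bound $(Np^2\tau\cdot N\tau^2)^{1/2}=Np^3\tau$. ∎

## 7. One flight of the tagged particle

Put $F=g_0(z_1(0))$. Let $Z'$ be the system obtained by deleting particle 1 at time $s$, and let $\xi_s=\xi(z_1(s),Z')$.

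For $s>0$, let $I_s$ be the event that particle 1 belongs to a clean pair of $[s-\tau,s]$. By (2), $\mathbb P(I_s)\le C\alpha\tau$. On $I_s$, let $t_e$ be the end of the collision window. Let $q=|q|\theta$ be the position of particle 1 relative to its partner at that time, and let $\omega$ be their relative speed. Define the turned line
$$z_1^{\theta'}=z_1(s)+\tfrac12\Big(\big(|q|+(s-t_e)\omega\big)(\theta'-\theta),\ \omega(\theta'-\theta)\Big).$$
Write $\langle\cdot\rangle$ for the average over $\theta'$ in the cell of $\theta$. For $s=0$, let $I_0$ be the sure event and put $z_1^{\theta'}=z_1(0)$.

Call $\psi(z,\xi)$ *admissible* if $|\psi|\le C$ and $|\psi(z,\xi)-\psi(\tilde z,\tilde\xi)|\le\kappa$ whenever $z\in\mathbb D$, $|z-\tilde z|\le a\epsilon^{0.94}$, and one of the following holds:

- $\xi=\tilde\xi=\dagger$;
- $\xi$ has regular $(b,v-v_*)$ and $|\xi-\tilde\xi|\le a\epsilon^{-0.06}$.

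Put $\bar\psi(z)=\int\psi(z,\xi)\,\pi_z(d\xi)$.

**Proposition 9.** For admissible $\psi$,
$$\Big|\mathbb E\Big[\mathbf 1_{I_s}F\,\Big(\psi(z_1(s),\xi_s)-\big\langle\bar\psi(z_1^{\theta'})\big\rangle\Big)\Big]\Big|\lesssim\tau p^{1/2}.$$

*Proof.* For $s=0$, use (2) and the one-line marginal of Lemma 5.

Let $s>0$, and let $I$ be the event $I_s$ with partner 2. By symmetry, it suffices to prove the estimate on $I$ with errors $\lesssim\epsilon^2\tau p^{1/2}$. We call such errors *negligible*. Let $Z''$ be the system obtained by deleting 1 and 2 at time $s$. For any system $Z$, write $G(z,Z)=\psi(z,\xi(z,Z))$.

On $I$, the relative state $r$ of the pair at time $s$ lies in a set of Lebesgue measure $\lesssim\epsilon^2\tau$. It determines the shifts $z_1^{\theta'}-z_1(s)$. By (2), for $f\ge0$,
$$\mathbb E[\mathbf 1_If(r,z_1(s),Z'')]\lesssim\epsilon^2\tau\,\sup_r\int_{|v|\le2V}\mathbb E_{\mu_{N-2}}f(r,z,Z'')\,dz. \tag{10}$$

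*Step 1: changing the environment.* By Lemma 4, $Z'$ and $Z''$ differ in at most $P$ segments. On $I$, the line $z_1(s)$ passes within $\epsilon$ of the line $z_2(s)$ before time $s-\kappa/2$. By (2) and (G2), the probability that it also hits one of these segments is at most $P\epsilon^4$. So we may replace $Z'$ by $Z''$.

By Lemma 4 again, $Z''$ and $Y$ differ in at most $2p^{1/2}N$ trajectories. By (G1), the lines that nearly hit either version of these have measure $\lesssim p^{1/2}$. By (10), we may therefore exchange $Z''$ and $Y$ at negligible cost. This holds for $z_1(s)$ and for the turned lines.

Call $(z,Y)$ *stable* if each window contains at most one near hit, and every near hit satisfies the following conditions:

- $|v_*|\le V-1$ and $|v-v_*|\ge\kappa$;
- $u$ lies in the window, at distance at least $\kappa$ from its ends;
- either $(b,v-v_*)$ is regular or $|b|\ge1+\kappa$.

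For $Z''$, the integrated probability of failure is $\lesssim h^2$ per window, by (2), (G1) and Lemma 1. Hence instability of $(z_1(s),Y)$ is negligible.

*Step 2: averaging the direction.* We claim that $G(z_1(s),Y)$ may be replaced by $\langle G(z_1^{\theta'},Y)\rangle$. By exchangeability, it suffices to show that
$$\Big|\mathbb E\sum_{i\text{ in a source}}F_i\Big(G(z_i(s),Y)-\big\langle G(z_i^{\theta'},Y)\big\rangle\Big)\Big|\lesssim Np^{5/2}\tau, \tag{11}$$
where $F_i=g_0(z_i(0))$. At a cost $\lesssim Nh$, we condition on $\mathcal G$ and keep only active sources.

Draw a second sample, denoted by tildes, from the conditional law of $\nu$ on the leaf of the first. By Lemma 6, the two truncated orbits differ by at most $2\delta$ at all nodes, except at the ends of terminal collisions and at $Nh$ or fewer other nodes. Call the latter nodes *moved*.

Discard $i$ if its time-zero node is moved, or if a starting node of its terminal collision $e$ is moved. Also discard $i$ if $z_i(s)$ nearly hits either version of a segment that starts at a moved node. By item 5 of $\mathcal G$, this discards $\lesssim Nh$ labels.

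For each remaining $i$, part 1 of Lemma 2 gives
$$|z_i(s)-\tilde z_i^{\,\theta_e}|\le P\delta .$$
Here $\theta_e$ is the direction in the first sample, oriented towards $i$. If $(z_i(s),Y)$ is stable, then the two lines hit the same segments of their respective environments. The data of these hits differ by at most $P\delta/\epsilon$. By admissibility,
$$F_i\,G(z_i(s),Y)=\tilde F_i\,G(\tilde z_i^{\,\theta_e},\tilde Y)+O(\kappa).$$
Unstable labels were bounded in Step 1.

Given the second sample, the main term on the right depends only on $\theta_e$, whose law is its conditional law on the leaf. By Proposition 8, we may replace this law by the uniform one, at a total cost $\lesssim Np^3\tau$. The second sample also has law $\nu$, so (11) follows.

*Step 3: computing the average.* By Step 1, we may return from $Y$ to $Z''$. If $|\theta'-\theta''|\ge\kappa a$, the corresponding turned lines stay at least $a/P\ge\epsilon^{3/5}$ apart. The other pairs of directions form a fraction $O(\kappa^2)$ of all pairs. Expanding the square and applying Lemma 5 gives, for fixed $r$,
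$$\int_{|v|\le2V}\mathbb E_{\mu_{N-2}}\big\langle G(z^{\theta'},Z'')-\bar\psi(z^{\theta'})\big\rangle^2\,dz\lesssim h .$$
Cauchy–Schwarz and (10) finish the proof. ∎

## 8. Proof of Theorem B

Write $f_N=Mg_N(t)$ and $f^\alpha=Mg^\alpha(t)$. Every fixed positive power of $p$ or $\epsilon$, multiplied by $N^{o(1)}$, is $o(e^{-\ell/2})$.

### 8.1 Regularity

Translation invariance gives $|\nabla_xg_N|,|\nabla_xg^\alpha|\le1$. In both dynamics, a collision of the tagged particle in a given period has probability $\lesssim\tau$. It therefore suffices to treat $t\in\tau\mathbb N$.

Boosting all velocities by $y'$ changes $\mu_N$ by at most $C\sqrt N|y'|$ in total variation. By Galilean invariance,
$$\|f_N(\cdot+(y,y'))-f_N\|_1\le C(|y|+\sqrt N|y'|). \tag{12}$$

Let $\mathsf z_u=(\mathsf x_u,\mathsf v_u)$ be the jump process generated by $v\cdot\nabla_x+\mathcal L_\alpha$. Its jump rate is $\alpha\mathsf n(v)$, where $\mathsf n(v)=\pi\int|v-v_*|M(v_*)dv_*\ge1$. Conservation of energy gives $\mathcal L_\alpha|v|^2\le C\alpha(1+|v|)$. So the process does not explode, and $\mathsf E_z|\mathsf v_u|\lesssim1+|v|$ for $u\le T$.

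A boost by $|y'|\le1$ changes the jump kernel by at most $C\alpha(1+|v|)|y'|$ in total mass. By coupling, it changes the law of the process started at a given point by $\lesssim(1+|v|)|y'|$. Consequently,
$$\|f^\alpha(\cdot+(y,y'))-f^\alpha\|_1\lesssim|y|+|y'|. \tag{13}$$

### 8.2 Most flights are good

Call a period *bad* if the cluster of particle 1 in it has at least three particles, or if one of the following occurs in one of its windows:

- particle 1 is neither a singleton of speed at most $V$ nor in a regular collision;
- its free flight comes within $\epsilon$ of the free flight of a particle that is not its partner.

The first window event has probability $\lesssim h^2$, by (1) and (5). If only the second occurs, then either particle 1 also has a partner, or the other particle lies in a nontrivial window cluster not containing 1. Each case has probability $\lesssim h^2$, by (2), (5) and (G1). So a period is bad with probability $\lesssim\tau^2$.

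The times $s$ at which $I_s$ holds cut $[0,t]$ into *flights*, the last of which may have length zero. Their expected number is at most $C\alpha$. A flight starting at $s$ is *long* if $\xi_s=\dagger$ and $s'<t$. It is *good* if it is not long and contains no bad period.

Apply Proposition 9 with $g_0=1$ and $\psi=\mathbf 1_{\xi=\dagger}$. When $s'<t$ we have $\bar\psi\le e^{-\alpha L}\le2e^{-\ell}$. Hence
$$\mathbb E\,\#\{\text{flights that are not good}\}\le C\alpha e^{-\ell}+N^{o(1)}p^{1/2}\le Ce^{-\ell/2}. \tag{14}$$

The system $Z'$ agrees with the true system until particle 1 next interacts. So for a good non-final flight, $\xi_s$ is exactly the incoming data of the next collision. For a good final flight, $s'=t$, $\xi_s=\dagger$, and particle 1 is free on $[s,t]$.

### 8.3 Test functions that are smooth at scale $\epsilon^{1/3}$

Let $|\phi|\le C$ and $\operatorname{Lip}\phi\le C\epsilon^{-1/3}$. Put $\phi_u(z)=\mathsf E_z\phi(\mathsf z_{t-u})$. For $|v|\le10V$ we have $|(\partial_u+v\cdot\nabla_x)\phi_u|\lesssim1$. By the coupling in §8.1, $\phi_u$ has Lipschitz constant $\lesssim\epsilon^{-1/3}$ in $(u,x,v)$ on that set. Define
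$$\psi_s(z,(u,b,v_*))=\phi_u(x+(u-s)v,v'),\qquad\psi_s(z,\dagger)=\phi_{s'}(x+(s'-s)v,v).$$
This function is admissible for $a=\epsilon^{1/2}$. The Markov property gives $\bar\psi_s=\phi_s$. Also,
$$|\langle\phi_s(z_1^{\theta'})\rangle-\phi_s(z_1(s))|\lesssim a\epsilon^{-1/3}=\epsilon^{1/6}.$$

Write $\phi(z_1(t))-\phi_0(z_1(0))$ as the sum of the increments of $\phi_u(z_1(u))$ over the flights. Over a good flight starting at $s$, the increment is $\psi_s(z_1(s),\xi_s)-\phi_s(z_1(s))$, up to an error $\lesssim\tau$. Over any other flight, the error is bounded by a constant.

Multiply by $F$ and take expectations. Proposition 9, summed over $s$, and (14) give
$$\Big|\int(f_N-f^\alpha)\phi\Big|\le Ce^{-\ell/2}. \tag{15}$$

### 8.4 Arbitrary test functions

Let $|\phi|\le1$. We may assume that $\phi$ is supported in $|v|\le V$. By (12) and (13), we may also mollify it in $x$ at scale $\kappa$.

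Take a Schwartz kernel in $v$ whose Fourier transform equals $1$ on the unit ball. Let $\phi^1$ and $\phi^2$ be the convolutions of $\phi$ with this kernel at scales $\epsilon^{1.03}$ and $\epsilon^{1/3}$. By (12) and (13),
$$\Big|\int f_N(\phi-\phi^1)\Big|\lesssim\epsilon^{0.03},\qquad\Big|\int f^\alpha(\phi-\phi^2)\Big|\lesssim\epsilon^{1/3}.$$
Estimate (15) applies to $\phi^2$. It remains to bound $\int f_N\chi$, where $\chi=\phi^1-\phi^2$. The function $\chi$ is bounded, satisfies $\|\chi\|_{L^2}\lesssim1$, and has only velocity frequencies of size at least $\epsilon^{-1/3}$.

For $s$ with $s'=t$, put $\psi_s=\chi(x+(t-s)v,v)\mathbf 1_{\xi=\dagger}$. This is admissible for $a=\epsilon^{1/8}$, since $a\epsilon^{0.94}\epsilon^{-1.03}=\epsilon^{0.035}$. Among good flights, only the final one contributes. So (14) and Proposition 9 give
$$\int f_N\chi=\sum_{s:\,s'=t}\mathbb E\big[\mathbf 1_{I_s}F\langle\bar\psi_s(z_1^{\theta'})\rangle\big]+O(e^{-\ell/2}),\qquad\bar\psi_s=e^{-\alpha\mathsf n(v)(t-s)}\chi(x+(t-s)v,v).$$

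The term $s=0$, if present, pairs $\chi$ with $M(v)g_0(x-tv,v)e^{-\alpha\mathsf n(v)t}$. This function satisfies the bound (13), so the term is $\lesssim\epsilon^{1/3}$.

For $s>0$, freeze the exponential factor and the spatial argument of $\chi$ at $\theta'=\theta$. This changes the average by at most $Pa$. What remains is the average of $\chi$ over the velocities $v+\frac\omega2(\theta'-\theta)$, with $\omega\ge\kappa$.

Each cell is foliated by two uniformly transverse families of great-circle arcs. For any frequency $k$, on one of these families the phase $k\cdot\theta'$ is a sinusoid of amplitude at least $|k|/C$. Van der Corput's lemma therefore gives
$$|\langle e^{ik\cdot\theta'}\rangle|\le Ca^{-1}|k|^{-1/2}.$$
By Plancherel's theorem, the average of $\chi$ has $L^2(dz)$ norm at most $Pa^{-1}\epsilon^{1/6}=P\epsilon^{1/24}$. By (10), the sum over $s>0$ is at most $P\epsilon^{1/24}$.

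Hence $\|f_N-f^\alpha\|_1\le Ce^{-\ell/2}$, which is Theorem B. ∎

## 9. Proof of Theorem A

The grazing limit is treated in [5]. We include a short proof for completeness.

Let $\lambda=\alpha^{-1/2}$. With hats denoting unit vectors,
$$v'-v=\tfrac\omega2\big(\sin\vartheta\,\hat b-(1-\cos\vartheta)\hat w\big).$$
Integrating the force along the path gives $\vartheta\le C\lambda/\omega^2$; this is trivial when $\omega^2\le C\lambda$. It also gives $\vartheta/\lambda\to2|\nabla W(b)|/\omega^2$ as $\lambda\to0$.

Let $\phi\in C_c^\infty(\mathbb R^3)$, and expand $\phi(v')-\phi(v)$ to second order. The term linear in $\hat b$ integrates to zero. The remaining integrand of $\mathcal L_\alpha\phi$ is bounded by $C_\phi M(v_*)(\omega^{-1}+\omega^{-2})$. By dominated convergence, $\mathcal L_\alpha\phi\to\mathcal L\phi$ pointwise and boundedly, hence in $L^2(M)$.

Integration by parts in $v_*$ shows that $\mathcal L=M^{-1}\nabla_v\cdot(M\mathsf D\nabla_v)$, where
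$$\mathsf D(v)=A\int M(v_*)\,\frac{\mathrm{Id}-\hat w\otimes\hat w}{|w|}\,dv_*$$
is smooth, bounded and positive definite.

Let $\mathcal D$ be the span of the functions $e^{2\pi ik\cdot x}\phi(v)$ with $k\in\mathbb Z^3$ and $\phi\in C_c^\infty$. We claim that $(1+v\cdot\nabla_x-\mathcal L)\mathcal D$ is dense in $L^2(M)$. A Fourier mode $f$ of a function orthogonal to this range solves $(1-2\pi ik\cdot v-\mathcal L)f=0$, so it is smooth by ellipticity. Test this equation against $\chi_R^2\bar fM$, where $\chi_R$ is a cutoff at radius $R$, and take real parts. This gives
$$\int\chi_R^2|f|^2M\le\int|f|^2\,\nabla\chi_R\cdot\mathsf D\nabla\chi_R\,M\longrightarrow0 .$$
So $f=0$, which proves the claim.

The Boltzmann semigroups are contractions on $L^2(M)$. Their generators converge on $\mathcal D$, and the range condition just proved holds. The Trotter–Kato theorem [11, Theorem III.4.9] then gives $g^\alpha\to g$ in $L^2(M)$, uniformly on $[0,T]$.

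For $g_0\in W^{1,\infty}$, both $g_N$ and $g^\alpha$ are bounded by $\|g_0\|_\infty$. So Theorem B gives $g_N-g^\alpha\to0$ in $L^2(M)$, uniformly on $[0,T]$. Finally, $g_0\mapsto g_N(t)$ and $g_0\mapsto g(t)$ are contractions on $L^2(M)$. The general case follows by density. ∎
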